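\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Horocycle Orbits at Polynomial Times]
{Equidistribution of All Horocycle Orbits along Almost Every Polynomial of Large Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Shah's conjecture on sparse horocycle orbits for almost every polynomial of large degree. Let $\Gamma$ be any lattice in $PSL(2,\R)$. For almost every real polynomial $p$ of degree $d$, every non-periodic horocycle orbit in $\Gamma\backslash PSL(2,\R)$ equidistributes at the times $p(n)$ and $\lfloor p(n)\rfloor$. Here $d\ge 11$ if the quotient is compact, and $d\ge 45$ otherwise. On compact quotients we obtain a uniform rate, which approaches square root cancellation as $d$ grows, and we prove density for $d\ge 6$. For an arbitrary unipotent flow, we extend Ratner's equidistribution theorem, at every point, to typical sums of fractional powers with any prescribed polynomial growth.
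\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\{\phi_t\}$ be a flow on a locally compact space $X$. The orbit of $x$ is \emph{equidistributed at the times} $t_n$, with respect to a probability measure $m$, if
$$\frac1N\sum_{n=1}^N f(\phi_{t_n}x)\longrightarrow \int_X f\,dm\qquad\text{for all } f\in C_c(X).$$
Our subject is the case of the horocycle flow on $\Gamma\backslash PSL(2,\R)$ and of times given by a polynomial. The integer parts of these times give sparse orbits of the horocycle map. We are after statements that hold for \emph{every} $x$.

In continuous time the picture is complete. Furstenberg \cite{Fu} and Dani-Smillie \cite{DS} proved that every non-periodic horocycle equidistributes, and rates are due to Burger \cite{Bu}, Flaminio-Forni \cite{FF} and Str\"ombergsson \cite{Stro}. Ratner \cite{Ra2} found the distribution of every orbit of every unipotent flow. At polynomial times, Bourgain's ergodic theorem \cite{Bo} gives convergence for almost every point. Shah \cite{Sh} and Margulis \cite{Ma} conjectured that for unipotent flows no point is exceptional. The conjecture is usually stated for polynomials and for the powers $n^c$.

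The first case was settled by Venkatesh \cite{Ve}, who treated $n^c$ on compact quotients for $c$ slightly larger than $1$. Tanis \cite{Ta} solved the cohomological equation for horocycle maps and used it to estimate their ergodic sums. Tanis-Vishe \cite{TV} and Flaminio-Forni-Tanis \cite{FFT} made the range of $c$ independent of the lattice, the latter reaching $c<14/13$, and Streck \cite{Stre} extended Venkatesh's theorem to non-compact quotients. On non-compact quotients, Kanigowski-Radziwi\l\l\ \cite{KR} proved that non-periodic orbits are dense at the times $n^c$ for all $c<2$. For polynomials, Katz \cite{Ka} showed that the exceptional points have less than full Hausdorff dimension. The parallel question for primes is studied in \cite{SU} and \cite{FKR}. For a prescribed lattice, such as the modular group, we know of no earlier example of a nonlinear polynomial along which every non-periodic orbit is even dense.

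Venkatesh's method approximates the times by arithmetic progressions that are much longer than their step, and a nonlinear polynomial admits no such approximation. We estimate instead a high moment of the ergodic sum, over the starting point and over the coefficients of the polynomial. The decoupling theorem of Bourgain-Demeter-Guth \cite{BDG} makes this moment so small that a typical polynomial has no room for even one exceptional point.

\subsection{Preliminary definitions}

Let $G$ be a connected Lie group of dimension $h$, let $\Gamma$ be a lattice, and let $\mu$ be the invariant probability measure on $X=\Gamma\backslash G$. Let $U$ be an element of the Lie algebra with $\ad U$ nilpotent, and put $u_t=e^{tU}$. The associated \emph{unipotent flow} is $x\mapsto xu_t$. By Ratner's theorem \cite{Ra2}, the closure of the orbit of $x$ carries a homogeneous probability measure $\mu_x$, and
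\begin{equation}\label{ratner}
\lim_{T\to\pm\infty}\frac1T\int_0^T f(xu_t)\,dt=\mu_x(f)\qquad\text{for all } f\in C_c(X).
\end{equation}
Choose a Jordan basis $Y_1,\dots,Y_h$ for $\ad U$, let $j_i$ be the largest integer with $(\ad U)^{j_i}Y_i\ne0$, and set
$$\kappa:=j_1+\dots+j_h.$$
This number is the slow entropy of the flow \cite{KVW}. The norms $\|\cdot\|_{C^k}$ and the $L^2$ Sobolev norms $\|\cdot\|_{W^s}$ are defined by left invariant vector fields.

The \emph{horocycle flow} is the case $G=PSL(2,\R)$, where we write
$$u_t=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad u^-_\sigma=\begin{pmatrix}1&0\\ \sigma&1\end{pmatrix},\qquad D_\lambda=\begin{pmatrix}\lambda^{1/2}&0\\0&\lambda^{-1/2}\end{pmatrix}.$$
Here $\kappa=3$, and $\mu_x=\mu$ unless $x$ is periodic.

We write $y^+=\max(y,0)$. An estimate containing $\eps$ holds for every $\eps>0$, with a constant that may depend on $\eps$. The words ``almost every polynomial'' refer to Lebesgue measure on the coefficients.

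\subsection{Harmonic analysis}

Fix a real even Schwartz function $\psi$ such that $\hat\psi=1$ on $[-1,1]$ and $\supp\hat\psi\subset[-2,2]$. For $W>0$, a function $F$ on $\R$ and a function $f$ on $X$, define the local averages
$$A_WF(t):=\int_\R F(t+Ws)\psi(s)\,ds,\qquad A_Wf(x):=\int_\R f(xu_{Ws})\psi(s)\,ds.$$

We use the decoupling theorem \cite{BDG}, \cite{GLYZ} in the following form. Let $k\ge1$, $P\ge k(k+1)$ and $B\ge1$. Let $K$ be a power of two and let $L:\R^D\to\R^k$ be linear and surjective. Suppose $g_1,\dots,g_K$ are Schwartz functions on $\R^D$ such that $L(\supp\hat g_i)$ lies within distance $BK^{-k}$ of the arc
$$\{(s,s^2,\dots,s^k): (i-1)/K\le s\le i/K\}.$$
Then
\begin{equation}\label{dec}
\Big\|\sum_{i}g_i\Big\|_{L^P}\le C_{k,P,B,\eps}\,K^{\frac12-\frac{k(k+1)}{2P}+\eps}\Big(\sum_{i}\|g_i\|_{L^P}^2\Big)^{1/2}.
\end{equation}
The routine reduction of \eqref{dec} to the statement in \cite{GLYZ} is recalled in Appendix A.

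\subsection{Statement of results}

\begin{theorem}\label{main}
Let $\Gamma$ be a lattice in $PSL(2,\R)$. Let $d\ge11$ if $X$ is compact, and let $d\ge45$ otherwise. Then for almost every real polynomial $p$ of degree $d$, the following holds for every $x\in X$.

The sequence $xu_{p(n)}$ is equidistributed with respect to $\mu_x$. If $x$ is not periodic, the sequence $xu_{\lfloor p(n)\rfloor}$ is also equidistributed with respect to $\mu$.
\end{theorem}

The point of the theorem is that the null set of polynomials does not depend on $x$. The method applies to more general times. Fix real numbers
$$c\ge c_1>c_2>\dots>c_l>0$$
and an arbitrary real sequence $b_n=O(n^c)$. For $\alpha\in\R^l$ and $a\ge0$, define
\begin{equation}\label{times}
t_n(\alpha):=b_n+\sum_{k=1}^l\alpha_kn^{c_k},\qquad S(a):=\sum_{k=1}^l\min\big(k,(c_k-a)^+\big).
\end{equation}
Polynomials of degree $d$ are the case $c=l=d$, $c_k=d+1-k$, $b_n=0$, since a constant term can be absorbed into $x$. For them $S(0)=\lfloor (d+1)^2/4\rfloor$, which exceeds $\kappa d$ when $d\ge4\kappa-1$.

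\begin{theorem}\label{rate}
Let $\Gamma$ be a cocompact lattice in $PSL(2,\R)$, suppose $S(0)>3c$, and let $\omega_n$ be complex numbers with $|\omega_n|\le1$. There is $\delta>0$ such that for almost every $\alpha$ there is $C_\alpha>0$ with
\begin{equation}\label{rateeq}
\sup_{x\in X}\Big|\frac1N\sum_{n=1}^N\omega_nf(xu_{t_n(\alpha)})\Big|\le C_\alpha\|f\|_{W^{12}}\,N^{-\delta}
\end{equation}
for all $N\ge1$ and all $f\in W^{12}(X)$ with zero average. For polynomials of degree $d$, one can take $\delta=\frac12-\frac{13}{d}$ once $d$ is large enough in terms of $\Gamma$.
\end{theorem}

Here are three cases of Theorem \ref{rate}. In each of them, every orbit on a compact quotient equidistributes.
\begin{itemize}
\item The times are the values at the primes of almost any polynomial of degree $d\ge11$.
\item The times are $n^c$, or the values of any given polynomial of degree $c$, plus almost any polynomial of degree $l$, where $\sqrt{12c}\le l\le c$.
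\item The times are $n^c$ plus almost any combination of $l$ given powers with exponents in $(\eta/2,\eta)$, where $0<\eta\le1\le c$ and $l\ge 6c/\eta$.
\end{itemize}

\emph{Remark}: For large $d$ and $\omega_n=1$, the exponent in \eqref{rateeq} cannot exceed $1/2$. Indeed, polynomial decay of correlations \cite{Ra1} makes the off-diagonal terms summable, so the $L^2(X)$ norm of the average is asymptotic to $\|f\|_{L^2}N^{-1/2}$.

For density we can lower the degree.

\begin{theorem}\label{dense}
Let $\Gamma$ be a cocompact lattice in $PSL(2,\R)$ and let $d\ge6$. For almost every real polynomial $p$ of degree $d$, the sequence $xu_{p(n)}$ is dense in $X$ for every $x\in X$.
\end{theorem}

The last theorem concerns all unipotent flows. It assumes neither arithmeticity nor a rate in \eqref{ratner}.

\begin{theorem}\label{unip}
Consider any unipotent flow on $X=\Gamma\backslash G$.

(i) Suppose $S(0)>\kappa c$. Then for almost every $\alpha$ and every $x\in X$, every weak-$*$ limit point of $\frac1N\sum_{n\le N}\delta_{xu_{t_n(\alpha)}}$ is invariant under the flow.

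(ii) Suppose $b_n=0$, $c_1=c\ge1$ and $S(c-1)>\kappa c$. Then for almost every $\alpha$ and every $x\in X$, the sequence $xu_{t_n(\alpha)}$ is equidistributed with respect to $\mu_x$.
\end{theorem}

By part (i), all orbits of a uniquely ergodic unipotent flow on a compact quotient equidistribute along almost every polynomial of degree at least $4\kappa-1$. Part (ii) applies, for any $c\ge1$ and any positive integer $q\ge2\kappa c$, to the times
$$n^c\big(\alpha_1+\alpha_2n^{-1/q}+\dots+\alpha_qn^{-(q-1)/q}\big),$$
because here $S(c-1)=(q+1)/2$.

These results do not settle Shah's conjecture in full. They do not decide any individual sequence, such as $n^2$, and for the horocycle flow they say nothing about polynomials of degree at most $5$.

The \emph{key idea} is a comparison of two exponents. Take a polynomial of degree $d$ and $n\le N$. If the ergodic sum is large at one point, then it is large on a Bowen ball of measure about $N^{-\kappa d}$. On the other hand, view the $n$-th term as a function of the coefficients. Its Fourier transform lives on the line through $(1,n,\dots,n^d)$, and these lines lie on the cone over the moment curve. Once the low frequencies are removed, decoupling shows that the sum is large with probability at most about $N^{-d^2/4}$. The quadratic exponent beats the linear one. The low frequencies are local time averages, and the theory of the continuous flow controls them.

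Moments were combined with polynomial divergence of orbits by Katz \cite{Ka}, in order to bound the dimension of the exceptional set. Our passage from a curve to the cone over it follows Pramanik-Seeger \cite{PS}. Decoupling for such cones was applied to projections in the directions of a curve by Gan-Guo-Wang \cite{GGW}.

\section{A mean value estimate}

\emph{Throughout this section}, fix $l\ge1$, distinct real numbers $e_0,\dots,e_l$, and real numbers $w_0\ge\dots\ge w_l$. Put
$$P:=l(l+1),\qquad \Sigma:=\sum_{k=1}^l\min(k,w_k^+).$$
Given real numbers $\lambda_0,\dots,\lambda_l$ and $\beta\in\R^{l+1}$, write
$$q_\beta(r):=\sum_{j=0}^l\beta_j\lambda_jr^{e_j}.$$
The number $N\ge2$ is real. Implied constants do not depend on $N$, on the $\lambda_j$, or on the functions $F_n$. The main result of the section is the following.

\begin{proposition}\label{mean}
Let $a\ge0$ and suppose $|\lambda_j|\ge N^{w_j+a}$ for all $j$. For $N<n\le2N$, let $F_n\in C^1(\R)$ satisfy $|F_n|\le 1$ and $|F_n'|\le1$. Then
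$$\int_{[-1,1]^{l+1}}\Big|\frac1N\sum_{N<n\le2N}(F_n-A_{N^a}F_n)\big(q_\beta(n/N)\big)\Big|^Pd\beta\ll N^{-\Sigma+\eps}.$$
\end{proposition}

\subsection{A single frequency band}

\begin{lemma}\label{band}
Suppose $|\lambda_j|\ge N^{w_j}$ for all $j$. For $N<n\le2N$, let $F_n$ be a continuous function with $|F_n|\le1$ and $\supp\hat F_n\subset\{1\le|\xi|\le4\}$. Then
$$\int_{[-1,1]^{l+1}}\Big|\frac1N\sum_{N<n\le2N}F_n\big(q_\beta(n/N)\big)\Big|^Pd\beta\ll N^{-\Sigma+\eps}.$$
\end{lemma}

\begin{proof}
Fix an integer $m>l$, and assume that $N$ is large. Let $K$ be the power of two with $K\le N^{1/m}<2K$. By an \emph{interval of level} $i$ we mean one of the $K^i$ equal half-open intervals that partition $(1,2]$.

A smooth partition of unity in frequency splits each $F_n$ into $O(K^l)$ uniformly bounded functions, with spectra in intervals of length $K^{-l}$ that do not depend on $n$. We also split the sum according to the interval of level $l$ that contains $n/N$. At the cost of a factor $O(K^{2l})$ in the $L^P$ norm, we may therefore assume that
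$$\supp\hat F_n\subset[\xi_0-K^{-l},\xi_0+K^{-l}],\qquad 1\le|\xi_0|\le4,$$
and that $n/N$ ranges over a single interval $I_0$ of level $l$.

Let $\chi$ be a Schwartz function on $\R^{l+1}$ with $|\chi|\ge1$ on $[-1,1]^{l+1}$ and with $\hat\chi$ supported in the unit ball. Define
$$g_n(\beta):=\chi(\beta)F_n\big(q_\beta(n/N)\big),\qquad g_I:=\sum_{n/N\in I}g_n.$$
These are Schwartz functions, and $\|g_n\|_{L^P}\ll1$. If $\zeta\in\supp\hat g_n$, there is $\xi$ with $|\xi-\xi_0|\le K^{-l}$ such that
\begin{equation}\label{support}
\zeta_j/\lambda_j=\xi\,(n/N)^{e_j}+O(N^{-w_j}),\qquad 0\le j\le l.
\end{equation}

We decouple one level at a time, using at each level as many coordinates as the errors in \eqref{support} allow. For $l<i\le m$, the integers $k\in\{1,\dots,l\}$ with $ik\le mw_k$ form an initial segment $\{1,\dots,k_i\}$, where $k_i=0$ if there are none. We claim that for every interval $I$ of level $i-1$,
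\begin{equation}\label{step}
\|g_I\|_{L^P}\ll K^{\frac12-\frac{k_i(k_i+1)}{2P}+\eps}\Big(\sum_{J\subset I}\|g_J\|_{L^P}^2\Big)^{1/2},
\end{equation}
where $J$ runs over the intervals of level $i$ in $I$.

If $k_i=0$, this follows from the triangle and Cauchy-Schwarz inequalities. Otherwise write $k=k_i$ and $I=(r_0,r_0+\rho]$. Then
\begin{equation}\label{scales}
\rho=K^{1-i}\le K^{-l}\le K^{-k},\qquad N^{-w_k}\le K^{-ik}=\rho^kK^{-k}.
\end{equation}
Let $\varphi(r)=(r^{e_0},\dots,r^{e_k})$. Its Wronskian is a power of $r$ times the Vandermonde determinant of $e_0,\dots,e_k$, so it does not vanish on $[1,2]$. Hence the matrix $\mathcal A$ with columns $\rho^j\varphi^{(j)}(r_0)/j!$, $0\le j\le k$, satisfies $\|\mathcal A^{-1}\|\ll\rho^{-k}$. By Taylor's formula,
$$\mathcal A^{-1}\varphi(r_0+\rho s)=(1,s,\dots,s^k)+O(\rho),\qquad 0\le s\le1.$$
Let $L\zeta\in\R^k$ consist of the last $k$ coordinates of
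$$\xi_0^{-1}\mathcal A^{-1}(\zeta_0/\lambda_0,\dots,\zeta_k/\lambda_k).$$
The map $L$ is linear and surjective. If $n/N=r_0+\rho s\in I$ and $\zeta\in\supp\hat g_n$, then \eqref{support} gives
$$L\zeta=(s,\dots,s^k)+O\big(K^{-l}+\rho+\rho^{-k}N^{-w_k}\big).$$
By \eqref{scales} the error is $O(K^{-k})$. So \eqref{dec} applies and proves \eqref{step}.

Now apply \eqref{step} for $i=l+1,\dots,m$. The savings add up to
$$\sum_{i=l+1}^m\frac{k_i(k_i+1)}2=\sum_{k=1}^lk\cdot\#\{i: l<i\le m,\ ik\le mw_k\}= m\Sigma+O_l(1).$$
An interval of level $m$ contains at most $2^m+1$ of the points $n/N$, so the sum of $\|g_J\|_{L^P}^2$ over such intervals is $O_m(N)$. Restoring the factor $K^{2l}$ and using $K^m\asymp_m N$, we get
$$\Big\|\frac1N\sum_ng_n\Big\|_{L^P}\ll_{m,\eps}N^{-1/2}K^{\frac m2-\frac{m\Sigma}{P}+m\eps+O_l(1)}\ll_{m,\eps} N^{-\frac{\Sigma}{P}+\eps+O_l(1/m)}.$$
Since $m$ and $\eps$ are arbitrary, the lemma follows.
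\end{proof}

\subsection{Proof of Proposition \ref{mean}}

Let $\tau$ run over the numbers $2^jN^{-a}$, $j\ge0$, and put
$$F_{n,\tau}:=A_{1/(2\tau)}F_n-A_{1/\tau}F_n.$$
The spectrum of $F_{n,\tau}$ lies in $\{\tau\le|\xi|\le4\tau\}$. The bounds on $F_n$ and $F_n'$ give $|F_{n,\tau}|\ll\min(1,\tau^{-1})$, and
$$F_n-A_{N^a}F_n=\sum_\tau F_{n,\tau}$$
uniformly on $\R$. Apply Lemma \ref{band} to the functions $t\mapsto F_{n,\tau}(t/\tau)$, with $\tau\lambda_j$ in place of $\lambda_j$. This is allowed because $|\tau\lambda_j|\ge N^{w_j}$. The contribution of $\tau$ to the $L^P$ norm is then
$$O\big(\min(1,\tau^{-1})N^{-\Sigma/P+\eps}\big).$$
As $\sum_\tau\min(1,\tau^{-1})\ll\log N$, the proposition follows. \qed

\section{A maximal estimate for unipotent flows}

\emph{Throughout this section}, the unipotent flow is arbitrary, the times are given by \eqref{times}, $P=l(l+1)$ and $|\omega_n|\le1$. Fix $0<a\le c$ and a compact set $\Omega\subset X$. For integers $N<N'\le2N$, define
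$$\Phi(x,N',\alpha):=\frac1N\sum_{N<n\le N'}\omega_n\,(f-A_{N^a}f)(xu_{t_n(\alpha)})$$
and
$$M_N(f,\alpha):=\max_{x\in\Omega}\ \max_{N<N'\le2N}|\Phi(x,N',\alpha)|.$$

\begin{proposition}\label{max}
Let $Q\subset\R^l$ be a translate of $[-1,1]^l$. Then, uniformly over $f$ with $\|f\|_{C^1}\le1$,
$$\int_QM_N(f,\alpha)^{P+h+1}\,d\alpha\ll N^{\kappa c-S(a)+\eps}.$$
\end{proposition}

\begin{proof}
Let $T=N^c$, so that $|t_n(\alpha)|\ll T$ for $n\le2N$ and $\alpha\in Q$. We first bound the maximum by a moment. For $\eta>0$, consider the box
$$\mathcal B(\eta):=\Big\{\sum_{i=1}^hy_iY_i:\ |y_i|\le\eta T^{-j_i}\Big\}.$$
If $\eta$ is smaller than a constant depending on $\Omega$, then
\begin{equation}\label{bowen}
\mu\big(x\exp\mathcal B(\eta)\big)\gg\eta^hT^{-\kappa}\qquad\text{for all }x\in\Omega.
\end{equation}
Since $\Ad(u_{-t})Y_i$ is a polynomial of degree $j_i$ in $t$, every $Y\in\mathcal B(\eta)$ satisfies
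$$|f(xe^Yu_t)-f(xu_t)|\ll\|\Ad(u_{-t})Y\|\ll\eta\,(1+|t|/T)^h.$$
Because $N^a\le T$ and $\psi$ is Schwartz, the same bound holds with $A_{N^a}f$ in place of $f$. Therefore
$$|\Phi(xe^Y,N'',\alpha)-\Phi(x,N',\alpha)|\ll\eta$$
whenever $Y\in\mathcal B(\eta)$ and $|N''-N'|\le\eta N$.

Fix $\alpha\in Q$, and let $M=M_N(f,\alpha)$ be attained at $(x,N')$. Note that $M\ll1$. Take $\eta$ to be a small constant multiple of $M$. Then $|\Phi(\,\cdot\,,N'',\alpha)|\ge M/2$ on $x\exp\mathcal B(\eta)$ for at least $\eta N$ values of $N''$. By \eqref{bowen},
\begin{equation}\label{supmoment}
M_N(f,\alpha)^{P+h+1}\ll T^\kappa\cdot\frac1N\sum_{N<N''\le2N}\int_X|\Phi(y,N'',\alpha)|^P\,d\mu(y).
\end{equation}

Next we estimate the moment. The flow preserves $\mu$, so
$$\int_Q\int_X|\Phi(y,N'',\alpha)|^P\,d\mu\,d\alpha=\frac12\int_X\int_{-1}^1\int_Q|\Phi(yu_{\beta_0T},N'',\alpha)|^P\,d\alpha\,d\beta_0\,d\mu.$$
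Fix $y$ and $N''$. Let $\alpha^0$ be the center of $Q$, and write $\alpha=\alpha^0+(\beta_1,\dots,\beta_l)$. Put
$$F_n(t):=\omega_nf(yu_{t_n(\alpha^0)+t})\quad\text{if }n\le N'',\qquad F_n:=0\quad\text{otherwise}.$$
The inner double integral is then the integral in Proposition \ref{mean}, with
$$(e_0,\lambda_0,w_0)=(0,N^c,c-a),\qquad (e_k,\lambda_k,w_k)=(c_k,N^{c_k},c_k-a)\quad(1\le k\le l).$$
For these values $\Sigma=S(a)$. So that integral is $O(N^{-S(a)+\eps})$, uniformly in $y$ and $N''$. Integrating \eqref{supmoment} over $Q$ finishes the proof.
\end{proof}

\begin{corollary}\label{local}
Suppose $S(a)>\kappa c$. Then for almost every $\alpha$, the following holds for every $x\in X$ and every $f\in C_c(X)$. As $N\to\infty$ through powers of two,
$$\max_{N<N'\le2N}\Big|\frac1N\sum_{N<n\le N'}(f-A_{N^a}f)(xu_{t_n(\alpha)})\Big|\longrightarrow0.$$
\end{corollary}

\begin{proof}
Take $\omega_n=1$. For $f\in C^1_c(X)$, Proposition \ref{max} shows that $\sum_iM_{2^i}(f,\alpha)^{P+h+1}$ is integrable on $Q$, so $M_{2^i}(f,\alpha)\to0$ almost everywhere on $Q$. Apply this to countably many cubes covering $\R^l$, countably many compact sets covering $X$, and a countable subset of $C_c^1(X)$ that is uniformly dense in $C_c(X)$. Since $M_N(\,\cdot\,,\alpha)$ is a seminorm bounded by a constant times $\|\cdot\|_\infty$, the conclusion extends to all $f\in C_c(X)$.
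\end{proof}

We will use the following observation without comment. If
$$\max_{N<N'\le 2N}\Big|\frac1N\sum_{N<n\le N'}z_n\Big|$$
tends to zero along the powers of two, then $\frac1N\sum_{n\le N}z_n\to0$ along all integers. A bound $O(N^{-\delta})$ with $\delta<1$ carries over in the same way.

\section{Equidistribution for unipotent flows}

In this section we prove Theorem \ref{unip}. Note that $S(a)$ is continuous in $a$.

\subsection{Invariance of limit measures}

Suppose $S(0)>\kappa c$. Choose $0<a\le c$ with $S(a)>\kappa c$, and let $\alpha$ be as in Corollary \ref{local}. Given $f\in C_c(X)$ and $s\in\R$, put $g(y)=f(yu_s)-f(y)$. Then
$$\|A_Wg\|_\infty\le\|f\|_\infty\,\|\psi(\,\cdot-s/W)-\psi\|_{L^1}\longrightarrow0\qquad\text{as }W\to\infty.$$
Corollary \ref{local}, applied to $g$, now gives $\frac1N\sum_{n\le N}g(xu_{t_n(\alpha)})\to0$ for every $x$. Thus every limit measure annihilates $g$, which proves part (i). \qed

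\subsection{Identification of the limit}

Under the hypotheses of part (ii), choose $c-1<a\le c$ with $S(a)>\kappa c$. Let $\alpha$ be as in Corollary \ref{local}, with $\alpha_1\ne0$. The function $t(y)=\sum_k\alpha_ky^{c_k}$ satisfies
$$|t(y)|\ll N^c,\qquad|t'(y)|\asymp N^{c-1},\qquad |t''(y)|\ll N^{c-2}$$
on $[N,2N]$, for large $N$. Fix $x\in X$ and $f\in C_c(X)$, and put
$$W=N^a,\qquad F(t)=f(xu_t)-\mu_x(f),\qquad H(t)=\int_0^tF(s)\,ds.$$
By Corollary \ref{local}, it is enough to show that $\sum_{N<n\le N'}A_WF(t(n))=o(N)$, uniformly in $N'\le2N$.

The derivative of $A_WF$ is $O(1/W)$, so
$$\sum_{N<n\le N'}A_WF(t(n))=\int_N^{N'}A_WF(t(y))\,dy+O(N^{c-a}),$$
and the error is $o(N)$. By \eqref{ratner}, $H(t)=o(|t|)$. Since $W\le N^c$, it follows that $A_WH(t(y))=o(N^c)$ uniformly on $[N,2N]$. Moreover $(A_WH)'=A_WF$. Integrating by parts, the last integral equals
$$\Big[\frac{A_WH(t(y))}{t'(y)}\Big]_N^{N'}+\int_N^{N'}A_WH(t(y))\frac{t''(y)}{t'(y)^2}\,dy=o(N).$$
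This proves part (ii). \qed

\section{Equidistribution of horocycle flows and maps}

From now on $G=PSL(2,\R)$, so that $h=\kappa=3$.

\subsection{Compact manifolds: proof of Theorem \ref{rate}}

By Burger's theorem \cite{Bu} (see also \cite{FF}), there is $0<\theta<1$, depending on $\Gamma$, such that every $f$ with zero average satisfies
$$\Big|\int_0^Tf(xu_t)\,dt\Big|\ll\|f\|_{C^4}|T|^{1-\theta}\qquad(x\in X,\ T\in\R).$$
Integration by parts against $\psi$ gives $\|A_Wf\|_\infty\ll\|f\|_{C^4}W^{-\theta}$.

Choose $0<a\le c$ with $S(a)>3c$, and set
\begin{equation}\label{delta}
\delta_0:=\min\Big(a\theta,\ \frac{S(a)-3c}{P+4}\Big).
\end{equation}
Then $0<\delta_0<1/2$, because $S(a)\le P/2$. For $f$ with zero average, let
$$E_N(f,\alpha):=\max_{x\in X}\max_{N<N'\le2N}\Big|\frac1N\sum_{N<n\le N'}\omega_nf(xu_{t_n(\alpha)})\Big|.$$
Proposition \ref{max} with $\Omega=X$, H\"older's inequality and the bound on $A_Wf$ give
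\begin{equation}\label{EN}
\int_QE_N(f,\alpha)\,d\alpha\ll\|f\|_{C^4}N^{-\delta_0+\eps}.
\end{equation}

To treat all $f$ at once, let $f_1,f_2,\dots$ be an orthonormal basis of the functions with zero average, made of eigenfunctions of the Laplacian of a left invariant metric and ordered by eigenvalue. As $\dim X=3$, Weyl's law says that the $j$-th eigenvalue is comparable to $j^{2/3}$. Hence
$$\|f_j\|_{C^4}\ll\|f_j\|_{W^6}\ll j^2,\qquad|\langle f,f_j\rangle|\ll j^{-4}\|f\|_{W^{12}}.$$
Let $0<\delta<\delta_0$. By \eqref{EN}, the function
$$C(\alpha):=\sum_{j\ge1}\sum_{i\ge1}j^{-4}\,2^{i\delta}E_{2^i}(f_j,\alpha)$$
is integrable on every $Q$, so it is finite almost everywhere. Expanding $f$ in the basis, we obtain $E_N(f,\alpha)\ll C(\alpha)\|f\|_{W^{12}}N^{-\delta}$ for $N=2^i$. Summing over dyadic blocks proves \eqref{rateeq}.

Finally, consider polynomials of large degree $d$. Take
$$a=\frac1{2\theta},\qquad l=\Big\lfloor\frac{d+1-a}2\Big\rfloor.$$
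Use only the top $l$ coefficients as parameters and put the other terms into $b_n$, which is harmless by Fubini's theorem. For $k\le l$ we have $c_k-a=d+1-k-a\ge k$, so $S(a)=P/2$. Since $P\sim d^2/4$, formula \eqref{delta} gives
$$\delta_0=\frac12-\frac{3d+2}{P+4}=\frac12-\frac{12+o(1)}d.$$
This exceeds $\frac12-\frac{13}d$ for large $d$. \qed

\subsection{Manifolds with cusps}

Suppose $X$ is not compact. Now $A_Wf$ does not converge uniformly, and we must show that few sample points fall where it is far from $\mu(f)$.

Choose $\sigma_1,\dots,\sigma_\nu\in G$ so that the points $\sigma_j\infty$ represent the cusps of $\Gamma$. For $x=\Gamma g$, let $\mathcal V(x)\subset\R^2$ be the set of row vectors $\pm(0,1)\sigma_j^{-1}\gamma g$ with $\gamma\in\Gamma$ and $1\le j\le\nu$. We use three standard facts.
\begin{itemize}
\item Every bounded subset of $\mathcal V(x)$ is finite.
\item There is $c_\Gamma>0$ such that $|\det(v,v')|\ge c_\Gamma$ for all $v,v'\in\mathcal V(x)$ with $v'\ne\pm v$. This expresses the disjointness of small horoballs at the cusps.
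\item The point $x$ is periodic if and only if $v_1=0$ for some $v=(v_1,v_2)\in\mathcal V(x)$.
\end{itemize}
Note that $vu_t=(v_1,v_2+tv_1)$. Define
$$\Delta(y,W):=\min_{v\in\mathcal V(y)}\big(W|v_1|+|v_2|\big).$$
The next lemma is a consequence of \cite{Stro}, and we defer its proof to Appendix A.

\begin{lemma}\label{window}
Let $f\in C_c^\infty(X)$ and $\eta>0$. There is $R>0$ such that $|A_Wf(y)-\mu(f)|\le\eta$ whenever $W\ge R$ and $\Delta(y,W)\ge R$.
\end{lemma}

\begin{lemma}\label{few}
Let $x$ be non-periodic, let $p$ be any polynomial of degree $d\ge1$, and let $a>d/2$ and $R>0$. Then
$$\#\{N<n\le2N:\ \Delta(xu_{p(n)},N^a)<R\}=o(N).$$
\end{lemma}

\begin{proof}
Let $W=N^a$, and let $T\asymp N^d$ be a bound for $|p|$ on $[N,2N]$. If $n$ is counted, there is $v\in\mathcal V(x)$ with
\begin{equation}\label{cusp}
|v_1|<R/W,\qquad|v_2+p(n)v_1|<R.
\end{equation}
In particular $|v_2|\le R+T|v_1|$. Two such vectors, arising from any two values of $n$, have determinant at most $2R^2(W^{-1}+TW^{-2})$ in absolute value. This tends to zero because $a>d/2$. So for large $N$, a single vector $v=v^{(N)}$ serves for all the $n$ that are counted.

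We claim that $T|v_1^{(N)}|\to\infty$ along those $N$ for which the count is nonzero. Otherwise $v^{(N)}$ is bounded along a subsequence, and hence constant along a further one. Since $v^{(N)}_1\to0$, the point $x$ would be periodic.

By \eqref{cusp}, the values $p(n)$ in question therefore lie in an interval of length $2R/|v_1^{(N)}|=o(N^d)$. As $|p'|\asymp N^{d-1}$ on $[N,2N]$, there are $o(N)$ of them.
\end{proof}

\begin{proposition}\label{noncompact}
Let $d\ge45$. For almost every polynomial $p$ of degree $d$ and every non-periodic $x$, the sequence $xu_{p(n)}$ is equidistributed with respect to $\mu$.
\end{proposition}

\begin{proof}
The function $b\mapsto\sum_{k\ge1}\min(k,(b-k)^+)$ equals $\lfloor b^2/4\rfloor$ at positive integers and is linear between them. By convexity it is at least $(b^2-1)/4$. Taking $b=d/2+1$, we get
$$S(d/2)\ge\frac{d^2+4d}{16}>3d.$$
So Corollary \ref{local} applies with some $d/2<a\le d$. Let $f\in C_c^\infty(X)$. The functions $A_Wf$ are uniformly bounded, so Lemmas \ref{window} and \ref{few} give
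$$\frac1N\sum_{N<n\le2N}\big|A_{N^a}f(xu_{p(n)})-\mu(f)\big|\longrightarrow0.$$
Together with Corollary \ref{local}, this proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Since $d\ge11$, we have $S(0)>3d$, and Theorem \ref{unip}(i) applies. If $X$ is compact or $x$ is periodic, the closure of the orbit of $x$ is compact and $\mu_x$ is its only invariant probability measure. So $xu_{p(n)}$ is equidistributed with respect to $\mu_x$. The remaining case is Proposition \ref{noncompact}.

For the horocycle map, consider the flow $(y,s)\mapsto(yu_t,s+t)$ on $X\times\R/\Z$. It is a unipotent flow with $\kappa=3$, so Theorem \ref{unip}(i) applies to it as well. Discard a further null set of polynomials accordingly. Let $x$ be non-periodic, and let $m$ be a limit point of the empirical measures of
$$\big(xu_{p(n)},\ p(n)\bmod1\big).$$
The first marginal of $m$ is $\mu$, by what we have just proved, and $m$ is invariant. Thus $m$ is a joining of the horocycle flow, which is mixing, with the rotation flow on the circle. These flows are disjoint, so $m$ is the product of $\mu$ and Lebesgue measure. The map $(y,s)\mapsto yu_{-\{s\}}$ is continuous $m$-almost everywhere and carries $m$ to $\mu$. It carries the sequence above to $xu_{\lfloor p(n)\rfloor}$, which is therefore equidistributed. \qed

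\section{Proof of Theorem \ref{dense}}

An orbit that is not dense is badly distributed at every scale $N$. We use this to count the exceptional parameters one scale after another.

\subsection{Reduction to a covering estimate}

Write $p_\alpha(n)=\alpha_1n^d+\dots+\alpha_dn$. Given $x_0\in X$, a nonempty open set $O\subset X$ and $R\ge1$, let $\mathcal E$ be the set of all $z=(\sigma,\alpha)\in[-R,R]^{d+1}$ such that $|\alpha_1|\ge1/R$ and
$$x_0u^-_\sigma u_{p_\alpha(n)}\notin O\qquad\text{for all }n\ge1.$$
Let $\pi(\sigma,\alpha)=(\alpha_2/\alpha_1,\dots,\alpha_d/\alpha_1)$. It suffices to prove that $\pi(\mathcal E)$ is always a null set in $\R^{d-1}$.

Indeed, suppose that $\alpha_1\neq0$ and that the sequence $xu_{p_\alpha(n)}$ misses a nonempty open set $O'$. Choose $O$ from a countable base, with closure in $O'$. We can choose $x_0$ from a countable dense set so that $x=x_0u^-_\sigma D_\lambda u_s$, where $D_\lambda u_s$ is so close to the identity that $OD_\lambda u_s\subset O'$. Since
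$$xu_t=x_0u_\sigma^-u_{\lambda t}\,D_\lambda u_s,$$
the point $(\sigma,\lambda\alpha)$ belongs to $\mathcal E$ for some integer $R$. So $(\alpha_2/\alpha_1,\dots,\alpha_d/\alpha_1)$ lies in one of countably many sets $\pi(\mathcal E)$.

Index the coordinates of $z$ by $0,\dots,d$, and put
$$(e_0,e_1,e_2,\dots,e_d):=(2d,d,d-1,\dots,1).$$
The \emph{$N$-box} centered at $z^0$ is the set $\{z:|z_k-z^0_k|\le N^{-e_k}\text{ for all }k\}$. Let $\mathcal N(N)$ be the least number of $N$-boxes with centers in $\mathcal E$ that cover $\mathcal E$.

\begin{lemma}\label{cover}
Let $\eta=1/(4d)$. Then $\mathcal N(N)\ll N^{2d\eta+\eps}\,\mathcal N(N^{1-\eta})$.
\end{lemma}

Assume the lemma, and suppose $\mathcal E$ is not empty. The number $\gamma=\limsup\log\mathcal N(N)/\log N$ is finite and satisfies $\gamma\le2d\eta+(1-\eta)\gamma$. Hence $\gamma\le2d$. For large $N$, the image under $\pi$ of an $N$-box centered in $\mathcal E$ has measure $O(N^{-d(d-1)/2})$. Therefore
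$$|\pi(\mathcal E)|\ll N^{2d-d(d-1)/2+\eps}.$$
For $d\ge6$ and small $\eps$ this tends to zero, and Theorem \ref{dense} follows.

\subsection{Proof of Lemma \ref{cover}}

Let $N$ be large, and let $B$ be the $N^{1-\eta}$-box centered at $z^0=(\sigma^0,\alpha^0)\in\mathcal E$. Parametrize the doubled box by
$$z_k=z^0_k+2\beta_kN^{-(1-\eta)e_k},\qquad\beta\in[-1,1]^{d+1}.$$

We first show that on this box a change of $z$ acts as a shift of time. We use the identity
$$u^-_su_t=u_{t/(1+st)}\begin{pmatrix}(1+st)^{-1}&0\\ s&1+st\end{pmatrix}$$
with $s=\sigma-\sigma^0=O(N^{1/2-2d})$ and $t=p_\alpha(n)$, where $N<n\le2N$. The last matrix is within $O(N^{1/2-d})$ of the identity. Also $t=\alpha^0_1n^d+O(N^{d-1})$, so
$$\frac t{1+st}=t-st^2+O(N^{1-d})=t-s(\alpha_1^0)^2n^{2d}+O(N^{-1/2}).$$
Put $y_n=x_0u^-_{\sigma^0}u_{p_{\alpha^0}(n)}$. It follows that
\begin{equation}\label{shift}
\dist\big(x_0u^-_\sigma u_{p_\alpha(n)},\ y_nu_{q_\beta(n/N)}\big)\ll N^{-1/2},
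\end{equation}
where
$$q_\beta(r):=-2(\alpha^0_1)^2\beta_0N^{\eta e_0}r^{e_0}+2\sum_{k=1}^d\beta_kN^{\eta e_k}r^{e_k}.$$

Choose a maximal subset $Z$ of $\mathcal E\cap B$ in which no point lies in the $N$-box centered at another. The $N$-boxes centered in $Z$ cover $\mathcal E\cap B$, so it is enough to show that $\#Z\ll N^{2d\eta+\eps}$.

Fix a smooth function $f\ge0$, not identically zero, with compact support in $O$. Shrink the $N$-boxes centered in $Z$ by a small constant factor $\rho$. The resulting boxes are disjoint and lie in the doubled box. In the coordinates $\beta$, their union $\mathcal U$ has measure
\begin{equation}\label{lower}
|\mathcal U|\gg_\rho\#Z\cdot N^{-2d\eta-\eta d(d+1)/2}.
\end{equation}
On each of them $q_\beta(r)$ varies by $O(\rho)$, uniformly in $1\le r\le2$. Their centers lie in $\mathcal E$. So if $\rho$ is small enough in terms of $f$, $O$, $R$ and $d$, then \eqref{shift} gives
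$$f(y_nu_{q_\beta(n/N)})=0\qquad\text{for all }\beta\in\mathcal U,\ N<n\le2N.$$

Let $a>0$ be small. By unique ergodicity, $A_{N^a}f\ge\mu(f)/2$ on all of $X$ for large $N$. Hence
$$\Big|\frac1N\sum_{N<n\le2N}(f-A_{N^a}f)(y_nu_{q_\beta(n/N)})\Big|\gg1\qquad\text{for }\beta\in\mathcal U.$$
Apply Proposition \ref{mean} to a constant multiple of the functions $F_n(t)=f(y_nu_t)$, with $l=d$ and $w_k=\eta e_k-2a$. For $k\ge1$ we have $w_k\le1/4$, so $\Sigma\ge\eta d(d+1)/2-2da$. By Chebyshev's inequality,
$$|\mathcal U|\ll N^{-\eta d(d+1)/2+2da+\eps}.$$
Comparing with \eqref{lower} and recalling that $a$ is arbitrary, we conclude. \qed

\appendix
\section{}

\subsection{The inequality (\ref{dec})}

Suppose first that $D=k$ and that $L$ is the identity. Let $\gamma(s)=(s,\dots,s^k)$, and let $s_i$ be the midpoint of $[(i-1)/K,i/K]$. Let $\mathcal P_i$ be the parallelepiped centered at $\gamma(s_i)$ with edges $K^{-j}\gamma^{(j)}(s_i)$, $1\le j\le k$. By Taylor's formula, $\supp\hat g_i$ lies in the dilate $C\mathcal P_i$, where $C$ depends only on $k$ and $B$. For $P=k(k+1)$, and for functions with spectra in any fixed dilates of the $\mathcal P_i$, inequality \eqref{dec} is Theorem 1.2 together with Lemma 3.6 of \cite{GLYZ}.

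For larger $P$, choose functions $\Psi_i$ with uniformly bounded $L^1$ norms such that $\hat\Psi_i=1$ on $C\mathcal P_i$ and $\supp\hat\Psi_i\subset2C\mathcal P_i$. The operator $(g_i)\mapsto\sum_i\Psi_i*g_i$ has norm $O(K^\eps)$ from $\ell^2(L^{k(k+1)})$ to $L^{k(k+1)}$. By Cauchy-Schwarz, it has norm $O(K^{1/2})$ from $\ell^2(L^\infty)$ to $L^\infty$. Interpolation gives \eqref{dec}.

In general, a linear change of variables makes $L$ the projection onto the first $k$ coordinates, and it multiplies both sides of \eqref{dec} by the same number. Fix the last $D-k$ variables and apply the case already proved. Then integrate in those variables and use Minkowski's inequality, which applies because $P\ge2$. \qed

\subsection{Proof of Lemma \ref{window}}

Let $\dist(y)$ be the hyperbolic distance from the base point of $y$ to a fixed point of the surface. By Theorem 1 of \cite{Stro}, there is $\theta>0$ such that for $f\in C_c^\infty(X)$, $y\in X$ and $W\ge10$,
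$$\frac1W\int_0^Wf(yu_t)\,dt=\mu(f)+O_f(r^{-\theta}),\qquad r:=We^{-\dist(yD_W)}.$$
The height of $y$ in the cusps is $\max_{v\in\mathcal V(y)}\|v\|^{-2}$, so
$$e^{-\dist(y)}\asymp\min\Big(1,\min_{v\in\mathcal V(y)}\|v\|^2\Big).$$
Since $W\|vD_W\|^2=W^2v_1^2+v_2^2$, we get $r\asymp\min(W,\Delta(y,W)^2)$.

Suppose $W_i\to\infty$ and $\Delta(y_i,W_i)\to\infty$. For fixed $s>0$, both $\Delta(y_i,sW_i)$ and $\Delta(y_iu_{-sW_i},sW_i)$ are comparable to $\Delta(y_i,W_i)$. Hence, for every real $s$,
$$H_i(s):=\frac1{W_i}\int_0^{sW_i}\big(f(y_iu_t)-\mu(f)\big)\,dt\longrightarrow0.$$
Moreover $|H_i(s)|\le2\|f\|_\infty|s|$. By integration by parts and dominated convergence,
$$A_{W_i}f(y_i)-\mu(f)=-\int_\R\psi'(s)H_i(s)\,ds\longrightarrow0,$$
which proves the lemma. \qed

\end{document}
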